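\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\l{\lambda}
\def\e{\varepsilon}
\def\iu{\mathrm{i}}
\def\Op{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cW{\mathcal{W}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\sS{\mathsf{S}}
\def\sB{\mathsf{B}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{On the distribution of resonances emerging in large periodic and random samples in multi-dimensional space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
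We study an elliptic operator in $\R^d$, $d\geqslant2$, which is the Laplacian outside a large convex body $L\Om$ and has arbitrary bounded measurable coefficients inside it. The main examples are a finite crystal, a body glued from several crystals, and a finite piece of a random alloy. We show that as $L\to\infty$ the resonances near the positive semi-axis are distributed like the Dirichlet eigenvalues of the body. In the examples, they therefore follow the integrated density of states of the infinite medium. The upper bound holds for every operator. The asymptotic identity holds when a constant is added to the potential, in the whole body or only in a thin surface layer, for all values of the constant outside a set of Hausdorff dimension zero. In general the exceptional set is non-empty. For Anderson potentials the identity holds almost surely with no added constant, at all positive energies and all disorders, and it is attained already at the distance $L^{-1}\ln^5L$ from the real axis.
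\end{abstract}

\section{Introduction}

A finite piece of a medium placed in empty space lets waves escape, and its spectral data at positive energies are resonances, the poles of the continued resolvent \cite{DZ}. The infinite medium is described by its spectrum and its integrated density of states. A basic question is whether the resonances of a growing sample recover this density.

In dimension one the answer is known. Barra and Gaspard \cite{Bar} and Iantchenko \cite{Ia} described how the resonances of a truncated periodic potential accumulate at the spectral bands. For discrete periodic and Anderson operators, Klopp \cite{Kl} proved that the number of resonances near a real interval, divided by the length $L$ of the sample, converges to the density of states measure of the interval. The widths are of order $L^{-1}$ in the periodic case and exponentially small in the random one. Borisov and Golovina \cite{BG} considered operators in a cylinder, glued from distant perturbations joined by long periodic parts. They showed that finitely many resonances emerge from a point outside the spectra of the inner periodic parts, and conjectured that the number grows when the point belongs to one of these spectra.

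In all these models finitely many channels connect the sample with its exterior. A sample of size $L$ in $\R^d$ has about $L^{d-1}$ channels, some of them tangent to its surface, and resonance asymptotics are known only in special situations. Cardoso, Popov and Vodev \cite{CPV} obtained a Weyl law for smooth strictly convex transparent obstacles. Christiansen \cite{Ch1,Ch2}, Dinh and Vu \cite{DV} and Cunningham \cite{Cu} proved high energy results for generic compactly supported potentials. The result closest to ours is due to Sj\"ostrand \cite{Sj14} and concerns $-h^2\Delta+V$ with a regular potential supported in a smooth strictly convex domain. He added a small random perturbation whose number of parameters grows as a power of $h^{-1}$. With high probability, the number of resonances in rectangles of height about $h^{2/3}$ then agrees with the number of Dirichlet eigenvalues. A crystal of size $L=h^{-1}$ corresponds to the potential $V(x/h)$, which oscillates on the scale of the wavelength and is not covered by this result. To our knowledge, the density of states law has not been proved for a non-constant periodic medium, or for an Anderson model at all energies, in any dimension $d\geqslant2$.

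In the present work we prove this law in all dimensions $d\geqslant 2$ and for all convex samples, including cubes. The medium is arbitrary and needs no smoothness. The only genericity involved is that of one real number, and for Anderson potentials the randomness of the model already provides it. For a sample glued from several crystals we obtain a whole-space counterpart of the conjecture in \cite{BG}, with the exact leading term.

Several ingredients of the proof come from earlier work. The comparison with the Dirichlet problem through a determinant living near the boundary follows the strategy of \cite{Sj14}. The use of subharmonicity in a parameter goes back to \cite{Ch1}. Complex scaling close to a convex set is taken from \cite{SZ95}, in the distortion form of \cite{Hu}. Absorbing terms were related to resonances in \cite{St05}, and quasimodes in \cite{TZ,St99}. What we add is a decoupling of the sample from its exterior by operators of small finite rank, which needs no information on the medium, and two ways of bounding the resulting determinant from below.

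\section{Problem and results}

\subsection{Problem}

Let $\Om\subset\R^d$, $d\geqslant2$, be a non-empty bounded open convex set. For large $L$ we let $\Om_L:=L\Om$ and $\tau:=\ln^2L$. By $r(x)$ we denote the signed distance to $\partial\Om_L$, negative in $\Om_L$. Let $A$ be a symmetric matrix function, $b$ a vector function and $V$, $U$ scalar functions. All of them are real and measurable, and they may depend on $L$ in any way. Outside $\Om_L$ the matrix $A$ is the unit one and $b$, $V$, $U$ vanish. In $\Om_L$ we assume that
\begin{equation*}
c_0\leqslant A\leqslant c_0^{-1},\qquad |b|+|V|\leqslant c_0^{-1},\qquad 0\leqslant U\leqslant1,
\end{equation*}
with a fixed $c_0\in(0,1]$. We study the operator
\begin{equation*}
\Op_s:=-\Div A\nabla+\iu(b\cdot\nabla+\Div b)+V+sU
\end{equation*}
in $L_2(\R^d)$, defined by its form on $H^1:=H^1(\R^d)$. It is self-adjoint for real $s$. Its Dirichlet realization in $\Om_L$ is denoted by $\Op_s^D$. The parameter $s$ acts either in the bulk or near the surface, that is, one of the following conditions holds:
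\begin{itemize}
\item[(B)] $U\geqslant c_0$ in $\Om_L$;
\item[(S)] $U\geqslant c_0$ for $-\tau<r<0$, and $U=0$ for $r<-2\tau$.
\end{itemize}

\subsection{Analytic continuation}

For real $s$, the cut-off resolvent of $\Op_s$ continues meromorphically from the upper half-plane through $(0,\infty)$. Its poles are the resonances $\l_j$; positive eigenvalues, if any, are included. They coincide, with multiplicities, with the eigenvalues of the operator obtained from $\Op_s$ by complex scaling outside a large ball \cite{SZ91,Sj97}, \cite[Sect.~4.5]{DZ}. We always count them with these multiplicities.

For a non-negative $\chi\in C_0^2(0,\infty)$ and $\e>0$ we let
\begin{equation*}
n_L(\e,s):=\sum_{-\e\leqslant\IM\l_j\leqslant0}\chi(\RE\l_j),\qquad D_L(\e,s):=n_L(\e,s)-\tr\chi(\Op_s^D).
\end{equation*}
We recall that $\tr\chi(\Op^D_s)=O(L^d)$. The remainders will be expressed through
\begin{equation*}
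\Theta_p:=L^d|\ln\e|\Big(\e^{1/2}+\frac{\ln^2L}{\e^pL}\Big),\qquad p=1,2.
\end{equation*}

\subsection{Main results}

\begin{theorem}\label{th1}
Let $p=2$ under condition (B) and $p=1$ under condition (S). Fix $\chi$, a compact interval $J\subset\R$ and $\alpha\in(0,1]$. There exist $C$, $L_0$, $\e_0>0$, depending only on $\Om$, $c_0$, $\chi$, $J$, $\alpha$, such that for $L\geqslant L_0$ and $L^{-1}\ln^2L\leqslant\e\leqslant\e_0$ we have
\begin{gather}
D_L(\e,s)\leqslant CL^d\e^{1/3}|\ln\e|\quad\text{for all } s\in J,\label{m1}\\
\int_J|D_L(\e,s)|\,ds\leqslant C\Theta_1,\label{m2}\\
\mu\big\{s\in J:\ |D_L(\e,s)|>Ct\Theta_p\big\}\leqslant CLe^{-t}\quad\text{for all } t\geqslant1.\label{m3}
\end{gather}
Here $\mu$ is any Borel measure such that $\mu(J')\leqslant|J'|^\alpha$ for all intervals $J'$.
\end{theorem}

In the next two theorems $L$ runs through the integers, and $\mathrm{Res}_L(E',E'',\e)$ is the number of resonances in the rectangle $[E',E'']-\iu[0,\e]$, where $0<E'<E''$.

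\begin{theorem}\label{th2}
Let the coefficients be given for each $L$, with the same $c_0$ and the same condition (B) or (S). Let $\e^*_L:=L^{-1/2}\ln^3L$ in case (B) and $\e_L^*:=L^{-1}\ln^5L$ in case (S). There is a set $Z\subset\R$ of Hausdorff dimension zero such that
\begin{equation*}
D_L(\e_L,s)=o(L^d),\qquad L\to\infty,
\end{equation*}
for all $s\notin Z$, all $\chi$ and all sequences $\e_L\to0$ with $\e_L\geqslant\e_L^*$.

In particular, let $\Om$ be split into Jordan measurable parts $\Om^{(1)},\ldots,\Om^{(n)}$. Suppose that in $L\Om^{(k)}$ the coefficients $A$, $b$, $V$ are those of a periodic operator $\Op^{(k)}_{per}$ with integrated density of states $\cN^{(k)}$. If $U$ is the characteristic function of $\Om_L$ and $s\notin Z$, then
\begin{equation}\label{m4}
\lim_{L\to\infty}\frac{\mathrm{Res}_L(E',E'',\e_L)}{L^d}=\sum_{k=1}^n|\Om^{(k)}|\big(\cN^{(k)}(E''-s)-\cN^{(k)}(E'-s)\big),
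\end{equation}
provided the $\cN^{(k)}$ are continuous at the points involved. Under condition (S) the same is true with $s$ omitted in the right hand side.
\end{theorem}

\begin{theorem}\label{th3}
Let $V_\omega:=V_0+\sum_{j\in\mathbb{Z}^d}\omega_jv(\cdot-j)$. Here $V_0$ is real, bounded and $\mathbb{Z}^d$-periodic, and $v\geqslant0$ is bounded and compactly supported, with $\inf\sum_jv(\cdot-j)>0$. The $\omega_j$ are independent and have a common compactly supported density of bounded variation. Let $\cN$ be the integrated density of states of $-\Delta+V_\omega$. Then almost surely the resonances of $-\Delta+\mathbf{1}_{\Om_L}V_\omega$ satisfy
\begin{equation*}
\lim_{L\to\infty}\frac{\mathrm{Res}_L(E',E'',\e_L)}{L^d}=|\Om|\big(\cN(E'')-\cN(E')\big)
\end{equation*}
for all continuity points $E'$, $E''$ of $\cN$ and all $\e_L\to0$ with $\e_L\geqslant L^{-1}\ln^5L$.
\end{theorem}

We comment on the scope of these results. By (\ref{m4}), the resonances have positive density at a point $\l_0>0$ exactly when $\l_0$ lies in the spectrum of one of the operators $\Op_{per}^{(k)}+s$. This is the alternative proposed in \cite{BG}, now in the whole space and for $s\notin Z$; cylinders are not treated here. The proof also allows any bounded change of the coefficients on $o(L^d)$ unit cells, so localized distant perturbations may be inserted. Case (S) leaves the crystal unchanged and varies only its surface layer. Theorem~\ref{th3} makes no assumption on the spectral type of the infinite system.

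Estimate (\ref{m3}) gives power-saving remainders. Outside a set of $s$ of dimension zero, $D_L=O(L^{d-1/5}\ln^4L)$ for $\e=L^{-2/5}$ in case (B), and $D_L=O(L^{d-1/3}\ln^4L)$ for $\e=L^{-2/3}$ in case (S). By (\ref{m2}), the depth $L^{-1}\ln^5L$ suffices in case (B) as well, if convergence in $L_1(J)$ is meant. Up to the logarithm, this is the size of the widths in the one-dimensional periodic case.

The set $Z$ cannot be dropped. Indeed, if $A$ is the unit matrix, $b=0$ and $V=-s_0U$, then $\Op_{s_0}=-\Delta$ has no resonances. We do not know whether a prescribed value, say $s=0$, can be exceptional for a non-zero periodic potential. Convexity cannot simply be dropped either, since a cavity enclosed by a high potential creates its own resonances.

\section{Auxiliary problems}

In this section we build several comparison operators and estimate their resolvents. We fix compact intervals $I_0$ and $I=[E_-,E_+]$ with $E_->0$ and $\supp\chi\subset I_0\subset(E_-,E_+)$. We write $\l=E+\iu y$, assume only that $L^{-1}\leqslant\e\leqslant\e_0$, and let
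\begin{equation*}
\Sigma:=\{E\in I,\ |y|\leqslant3\e\},\quad \Sigma_\pm:=\{E\in I,\ \e\leqslant\pm y\leqslant2\e\},\quad \Sigma_0:=\{E\in I_0,\ |y|\leqslant2\e\}.
\end{equation*}
We also let $\ell:=|\ln\e|$ and $\delta:=K\e^{1/2}$. The large constant $K$ is fixed in Lemma~\ref{lm3}, and the constants appearing before that choice do not depend on it. After that $\e_0$ is taken small and $L_0$ large. Constants $C,c>0$ and symbols $O(\cdot)$ are uniform in $L$, $\e$, $\l$, $s$ and the coefficients.

Differential operators act from $H^1$ into $H^{-1}$, and their resolvents are normed as maps from $H^{-1}$ into $H^1$. The norm in $L_2$ is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_2$, and $\cI$ is the identity.

\subsection{Complex scaling near the sample}

Mollify the convex function $\operatorname{dist}(x,\Om)$ at scale $\delta$ with an even non-negative kernel, add $\delta|x|^2$, and call the result $g_\delta$. Let $\Phi$ be smooth and convex, with $\Phi(t)=0$ for $t\leqslant0$ and $\Phi'(t)=1$ for $t\geqslant1$. We put
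\begin{equation*}
F(x):=c_1\delta^2L^2\,\Phi\big(\delta^{-1}g_\delta(x/L)-C_0\big),
\end{equation*}
with $C_0$ large and $c_1$ small, depending only on $\Om$. The derivatives of order $k\geqslant2$ of $g_\delta$ are $O(\delta^{1-k})$, its Hessian is at least $2\delta$, and its gradient is bounded where $\Phi''\neq0$. Hence, with $C_1:=C_0+1$,
\begin{equation}\label{F}
\begin{gathered}
F=0\ \text{ for } r\leqslant\delta L,\qquad 0\leqslant F''\leqslant\tfrac1{10},\qquad F''\geqslant c\delta^2\ \text{ for } r\geqslant C_1\delta L,\\
|\partial^kF|\leqslant C(\delta L)^{2-k},\quad k=3,4.
\end{gathered}
\end{equation}
Moreover, $\nabla F-\varkappa x$ is a bounded function, where $\varkappa:=2c_1\delta^2$.

For real $|\theta|<2$, the unitary change of variables $x\mapsto x+\theta\nabla F(x)$ turns $-\Delta$ into $-\Div\sB\nabla+W$, where
\begin{equation*}
\mathcal{J}:=\cI+\theta F'',\qquad \sB:=\mathcal{J}^{-2},\qquad W:=\tfrac12\Div(\sB q)+\tfrac14\sB q\cdot q,\qquad q:=\nabla\ln\det\mathcal{J}.
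\end{equation*}
Let $\cP^{(0)}$ be this operator at $\theta=\iu$. For this value and large $K$,
\begin{equation}\label{B}
\RE\sB\geqslant\tfrac12,\qquad \IM\sB\leqslant-F'',\qquad |W|\leqslant C(\delta L)^{-2}\leqslant\e/4.
\end{equation}
We let $\cW_s:=\Op_s+\Delta$, $\cP_s:=\cP^{(0)}+\cW_s$ and $R_s(\l):=(\cP_s-\l)^{-1}$.

\begin{lemma}\label{lm1}
For real $s$, the eigenvalues of $\cP_s$ in $\Sigma$ coincide, with algebraic multiplicities, with the resonances of $\Op_s$. If $y>0$ and $e,e'\in L_2$ are supported in $\{r\leqslant2\}$, then $(R_s(\l)e,e')=((\Op_s-\l)^{-1}e,e')$.
\end{lemma}

\begin{proof}
Let $\mathcal{G}(\l,|x-x'|)$ be the kernel of the free resolvent. For real $\theta$ the transformed resolvent has the kernel
\begin{equation*}
\det\mathcal{J}(x)^{1/2}\,\mathcal{G}(\l,\varrho)\,\det\mathcal{J}(x')^{1/2},\qquad \varrho^2=z\cdot z,\quad z=x-x'+\theta\big(\nabla F(x)-\nabla F(x')\big).
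\end{equation*}
For complex $|\theta|<2$ we have $\big|\varrho^2|x-x'|^{-2}-1\big|<\frac12$. So for $\l=-1$ the kernel decays exponentially. By the Schur test it defines a map $L_2\to H^1$ holomorphic in $\theta$, which therefore remains a right inverse. For $\theta=\iu$ we have $\varrho=(1+\iu\varkappa)|x-x'|+O(1)$ at fixed $L$. Thus the right inverse continues in $\l$ to the sector $-2\arctan\varkappa<\arg\l\leqslant\pi$, which contains $\Sigma$ for large $K$. Since $\cP^{(0)}$ equals its transpose, we have found its resolvent $R^{(0)}$.

Take $\zeta\in C_0^\infty$ equal to one for $r\leqslant3$ and supported in $\{r<\delta L\}$. Then $\cW_s=\zeta\cW_s=\cW_s\zeta$, and
\begin{equation*}
\cP_s-\l=\big(\cI+\cW_sR^{(0)}(1-\zeta)\big)\big(\cI+\cW_s\zeta R^{(0)}\zeta\big)\big(\cP^{(0)}-\l\big).
\end{equation*}
The outer factors are holomorphically invertible, the first one because $(\cW_sR^{(0)}(1-\zeta))^2=0$. The operator $\zeta R^{(0)}\zeta$ is the continued cut-off free resolvent, so the middle factor does not depend on $F$. The same factorization holds for the usual scaling outside a large ball. Invertible holomorphic factors preserve characteristic values and their multiplicities \cite{GS}, and this proves the first statement. The factorization also gives $(R_se,e')=(\zeta R^{(0)}\zeta(\cI+\cW_s\zeta R^{(0)}\zeta)^{-1}e,e')$. For $y>0$ this formula applies to $F=0$ as well.
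\end{proof}

\subsection{Barrier and absorber}

Let $\RE\l\leqslant E_++2$. Fix $\sigma_0>0$ so large that, for $\RE s\geqslant\sigma_0$, the real part of the integrand in the form of $\Op_s-\l$ is at least $\frac{c_0}2|\nabla u|^2+|u|^2$ wherever $U\geqslant c_0$. From now on $s$ ranges in the square
\begin{equation*}
\sS:=\{|\RE s|\leqslant s_*,\ |\IM s|\leqslant s_*\},\qquad s_*:=\sigma_0+\max_J|s|+10.
\end{equation*}
For such $s$, the real parts of the integrands for $\Op_s-\l$, $\cP_s-\l$ and $\cP^{(0)}-\l$ are everywhere at least $\frac{c_0}2|\nabla u|^2-C_2|u|^2$, with some $C_2>0$.

Let $T:=4(C_2+1)$. We split $\R^d$ into equal cubes $Q$ of diameter at most one, with a fixed side $\rho$ such that $\rho^2T\leqslant c_0/4$. If $u_Q$ is the mean value of $u$ on $Q$, the Poincar\'e inequality gives
\begin{equation}\label{Po}
T\|u\|^2_{L_2(Q)}\leqslant T\|u_Q\|_{L_2(Q)}^2+\tfrac{c_0}4\|\nabla u\|^2_{L_2(Q)}.
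\end{equation}
Let $r_Q$ be the value of $r$ at the centre of $Q$. We form four families of cubes, numbered $0,1,2,3$:
\begin{equation*}
r_Q<-4\tau;\qquad |r_Q|\leqslant4\tau;\qquad 4\tau<r_Q\leqslant(C_1+2)\delta L;\qquad r_Q>(C_1+2)\delta L.
\end{equation*}
The orthogonal projector $\Pi_j$ replaces $u$ by $u_Q$ on the cubes of the $j$th family and by zero elsewhere. By convexity of $\Om$,
\begin{equation*}
\rank\Pi_0\leqslant CL^d,\qquad N:=\rank\Pi_1\leqslant C\tau L^{d-1},\qquad \rank\Pi_2\leqslant C\delta L^d.
\end{equation*}
The comparison operators are
\begin{align*}
\tilde\cP_s&:=\cP_s+T\Pi_1-\iu\delta^2\Pi_2, & \Op^{in}_s&:=\Op_s+T(\Pi_1+\Pi_2+\Pi_3),\\
\hat\cP_s&:=\tilde\cP_s+T\Pi_0, & \cP^{out}&:=\cP^{(0)}+T(\Pi_0+\Pi_1)-\iu\delta^2\Pi_2.
\end{align*}
Their resolvents are $\tilde R$, $\hat R$, $R^{in}$ and $R^{out}$. We call the terms with $T$ the barrier and the term with $\delta^2$ the absorber.

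Let $\mathcal{A}$ be one of $\Op_s$, $\cP_s$, $\cP^{(0)}$, with a barrier and an absorber on some cubes, minus a bounded $\l$ with $\RE\l\leqslant E_++2$. Its form is a sum of forms on the cubes, and
\begin{equation}\label{Ga}
\|u\|_{H^1}\leqslant C\big(\|u\|+\|\mathcal{A}u\|_{H^{-1}}\big).
\end{equation}
We call a cube \emph{forbidden} if the real part of its form is at least $\frac{c_0}4\|\nabla u\|^2_{L_2(Q)}+\|u\|^2_{L_2(Q)}$. By (\ref{Po}), each cube carrying the barrier is forbidden. So is each cube on which $U\geqslant c_0$, if $\mathcal{A}$ is built from $\Op_s$ with $\RE s\geqslant\sigma_0$.

\begin{lemma}\label{lm2}
Let $\mathcal{A}u=g$, and let all cubes meeting $\{r>t\}$ be forbidden. Then
\begin{equation*}
\|u\|_{H^1(\{r>t+\tau/2\})}\leqslant C\|g\|_{H^{-1}}+O(L^{-\infty})\|u\|_{H^1}.
\end{equation*}
The first term on the right can be omitted if $g=0$ in $\{r>t\}$. The same holds for the sets $\{r<t\}$ and $\{r<t-\tau/2\}$.
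\end{lemma}

\begin{proof}
Let $a_j$ be the sum of $\|u\|^2_{H^1(Q)}$ over the cubes with $r_Q>t+1+2j$. Take a $1$-Lipschitz cut-off $\zeta$ equal to one on the cubes entering $a_{j+1}$ and vanishing outside those entering $a_j$. Testing the equation with $\zeta u$ gives
\begin{equation*}
ca_{j+1}\leqslant C(a_j-a_{j+1})+C\|g\|_{H^{-1}}a_j^{1/2}.
\end{equation*}
Hence $a_{j+1}\leqslant\gamma a_j+C\|g\|_{H^{-1}}^2$ with a fixed $\gamma<1$, and the last term is absent if $g=0$ in $\{r>t\}$. It remains to iterate $[\tau/5]$ times and to recall that $\tau=\ln^2L$.
\end{proof}

\begin{lemma}\label{lm3}
If $K$ is large enough, then $\|\hat R\|+\|R^{out}\|\leqslant C/\e$ for $\l\in\Sigma$ and real $s$. The function $m(E):=\e^2\|R^{out}(E+\iu\e)\Pi_2\|_2^2$ satisfies, for $\l\in\Sigma$ and $E'\in I$,
\begin{equation}\label{mm}
\int_Im\,dE\leqslant C\e^{3/2}L^d,\qquad \e^2\|R^{out}(\l)\Pi_2\|_2^2\leqslant Cm(E')\quad\text{if } |E-E'|\leqslant2\e.
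\end{equation}
\end{lemma}

\begin{proof}
The operator $\cP^{out}$ is a particular case of $\hat\cP_s$. Let $g=(\hat\cP_s-\l)u$ and $\eta:=\|g\|_{H^{-1}}\|u\|_{H^1}$. Take a Lipschitz $\zeta$ with $0\leqslant\zeta\leqslant1$ and $|\nabla\zeta|\leqslant(\delta L)^{-1}$, vanishing for $r\leqslant C_1\delta L$ and equal to one for $r\geqslant(C_1+1)\delta L$. By (\ref{F}) and (\ref{B}), the real and imaginary parts of $(g,u)$ give
\begin{gather*}
\tfrac{c_0}2\|\nabla u\|^2+T\|(\Pi_0+\Pi_1)u\|^2\leqslant C_2\|u\|^2+\eta,\\
\delta^2\big(c\|\zeta\nabla u\|^2+\|\Pi_2u\|^2\big)\leqslant4\e\|u\|^2+\eta.
\end{gather*}
By the first inequality and (\ref{Po}), the integral of $|u|^2$ over the cubes of the families $0,1,2$ is at most $\frac14\|u\|^2+\|\Pi_2u\|^2+\eta$. Outside these cubes $\zeta=1$, and the real part of $(g,\zeta^2u)$ gives
\begin{equation*}
E_-\|\zeta u\|^2\leqslant C\|\zeta\nabla u\|^2+C\delta^2\|u\|^2+C\eta.
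\end{equation*}
We add the last two estimates and use the second inequality above:
\begin{equation*}
\|u\|^2\leqslant\big(\tfrac14+CK^{-2}+C\delta^2\big)\|u\|^2+C\delta^{-2}\eta.
\end{equation*}
We now fix $K$, and then $\e_0$, so that the bracket is at most $\frac12$. By (\ref{Ga}), $\|u\|_{H^1}\leqslant C\e^{-1}\|g\|_{H^{-1}}$. The adjoint operator obeys the same estimate, so the first statement follows.

The operator $\cP^{out}$ is m-sectorial and its numerical range lies in $\{\IM\l\leqslant\e/4\}$. Hence $\|e^{-\iu t\cP^{out}}\|\leqslant e^{\e t/4}$ for $t\geqslant0$. The Plancherel theorem yields $\int_\R\|R^{out}(E+\iu\e)f\|^2dE\leqslant C\e^{-1}\|f\|^2$. Summing over an orthonormal basis of the range of $\Pi_2$, we get the first bound in (\ref{mm}). The second one follows from $R^{out}(\l)=(\cI+(\l-\l')R^{out}(\l))R^{out}(\l')$ with $\l'=E'+\iu\e$.
\end{proof}

\subsection{Decoupling}

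In case (S) we call a pair $(\l,s)\in\Sigma\times\sS$ \emph{admissible} if $|y|\geqslant\e$. In case (B) we call it admissible if one of the following conditions holds, where $C_3$ is a large constant:
\begin{equation*}
\text{(a) } |y|\geqslant\e \text{ and } \operatorname{sgn}(y)\IM s\leqslant\e/2;\qquad \text{(b) } |\IM s|\geqslant C_3\e;\qquad \text{(c) } \RE s\geqslant\sigma_0.
\end{equation*}

\begin{lemma}\label{lm4}
For admissible pairs, $\|R^{in}\|\leqslant C/\e$.
\end{lemma}

\begin{proof}
Let $g=(\Op^{in}_s-\l)u$ and $z=(g,u)$. Then
\begin{equation*}
\RE z\geqslant c\|u\|^2_{H^1}-C\|u\|_{L_2(\Om_L)}^2,\qquad \IM z=\IM s\,(Uu,u)-y\|u\|^2.
\end{equation*}
Consider case (B). Under (a) we have $|z|\geqslant\frac\e2\|u\|^2$. Under (b) we have $c_0C_3\e\|u\|_{L_2(\Om_L)}^2\leqslant|z|+3\e\|u\|^2$. Under (c) all cubes are forbidden. If $C_3$ is large, each alternative gives $|z|\geqslant c\e\|u\|_{H^1}^2$, and the Lax--Milgram lemma applies.

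In case (S), Lemma~\ref{lm2} with $t=-4\tau+1$ shows that $(Uu,u)\leqslant C\|g\|^2_{H^{-1}}+O(L^{-\infty})\|u\|^2_{H^1}$. We substitute this into the formula for $\IM z$ and use (\ref{Ga}). This gives $\|u\|_{H^1}\leqslant C\e^{-1}\|g\|_{H^{-1}}$, and the adjoint is treated in the same way.
\end{proof}

Let $\psi$ be a $1$-Lipschitz cut-off equal to one for $r\leqslant2\tau$ and to zero for $r\geqslant2\tau+1$.

\begin{lemma}\label{lm5}
If $(\l,s)\in\Sigma\times\sS$ and $\|R^{in}\|\leqslant CL^{d+2}$, then $\tilde R$ exists and
\begin{equation}\label{par}
\tilde R=R^{in}\psi+R^{out}(1-\psi)+O(L^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation*}
(\tilde\cP_s-\l)\big(R^{in}\psi+R^{out}(1-\psi)\big)=\cI+(\tilde\cP_s-\Op_s^{in})R^{in}\psi+(\tilde\cP_s-\cP^{out})R^{out}(1-\psi).
\end{equation*}
The operator $\tilde\cP_s-\Op^{in}_s$ uses only the values of a function in $\{r>4\tau-1\}$, and $\tilde\cP_s-\cP^{out}$ uses only those in $\{r<0\}$. By Lemma~\ref{lm2} with $t=2\tau+1$ and $t=2\tau$ respectively, the last two terms are $O(L^{-\infty})$. The Neumann series gives a right inverse of the form (\ref{par}). It is two-sided, because $\tilde\cP_s-\l$ is a compact perturbation of the invertible operator $\hat\cP_{\RE s}-\l$.
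\end{proof}

\begin{lemma}\label{lm6}
Let $s$ be real. Let $\phi$ be supported in $\Sigma_0$, have Lipschitz constant $O(\e^{-1})$ and coincide with $\chi$ on $\R$. If $\tilde\l_j$ are the eigenvalues of $\tilde\cP_s$ in $\Sigma$, then both $\tr\chi(\Op_s^{in})$ and $\sum_j\phi(\tilde\l_j)$ are equal to $\tr\chi(\Op_s^D)+O(L^{d-1/2})$.
\end{lemma}

\begin{proof}
Let $k^{in}$ and $k^D$ be the eigenvalue counting functions of $\Op^{in}_s$ and $\Op_s^D$. On $\ker\Pi_0$ the form of $\Op_s^{in}$ is at least $(E_++3)\|u\|^2$, so $k^{in}(E_++2)\leqslant CL^d$. The two forms agree on $H_0^1(\Om_L)\cap\ker\Pi_1$, so $k^D\leqslant k^{in}+N$.

For the opposite bound take $\zeta_1^2+\zeta_2^2=1$ with $|\nabla\zeta_j|\leqslant CL^{-1/2}$, where $\zeta_1=1$ for $r\leqslant-2\sqrt L$ and $\zeta_1=0$ for $r\geqslant-\sqrt L$. The IMS localization formula gives
\begin{equation*}
(\Op_s^{in}u,u)\geqslant(\Op_s^D\zeta_1u,\zeta_1u)+(\Op_s^{in}\zeta_2u,\zeta_2u)-CL^{-1}\|u\|^2.
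\end{equation*}
The condition $\Pi_0\zeta_2u=0$ has codimension $O(L^{d-1/2})$. By the minimax principle, $k^{in}(E)\leqslant k^D(E+C/L)+CL^{d-1/2}$ for $E\leqslant E_++1$. Integrating these bounds against $\chi'$, we obtain the statement on $\tr\chi(\Op_s^{in})$.

Next, surround the eigenvalues of $\Op_s^{in}$ below $E_++2$ by open discs of radius $L^{-d-2}$. Outside the discs Lemma~\ref{lm5} applies, so all $\tilde\l_j$ lie in their union. Each component of the union has diameter and perimeter $O(L^{-2})$. Consider a component meeting $\Sigma_0$, and let $\tilde P$, $P^{in}$ be the Riesz projectors of $\tilde\cP_s$, $\Op_s^{in}$ for it. Since $R^{out}$ is holomorphic in $\Sigma$, integration of (\ref{par}) gives $\tilde P=P^{in}\psi+O(L^{-\infty})$. Lemma~\ref{lm2}, applied to the eigenfunctions, gives $P^{in}(1-\psi)=O(L^{-\infty})$. Thus $\|\tilde P-P^{in}\|<1$ and the ranks coincide. Therefore $\sum_j\phi(\tilde\l_j)=\tr\chi(\Op^{in}_s)+O(L^{d-2}\e^{-1})$.
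\end{proof}

\section{Resonances as zeroes of a determinant}

In this section we express the number of resonances through one non-negative superharmonic function of the parameter $s$.

\subsection{Two general estimates}

\begin{lemma}\label{lm7}
Let $\cK=\cK_1+\cK_2$ be a sum of finite rank operators with norms at most $\Lambda$, where $\Lambda\geqslant2$. Then
\begin{equation*}
\ln|\det(\cI+\cK)|-\RE\tr\cK_2\leqslant C\big(\rank\cK_1+\|\cK_2\|_2^2\big)\ln\Lambda
\end{equation*}
with an absolute constant $C$. If also $\|(\cI+\cK)^{-1}\|\leqslant\Lambda$, the same bound holds for the modulus of the left hand side.
\end{lemma}

\begin{proof}
Split the singular value decomposition as $\cK_2=\cK'+\cK''$, where $\cK'$ carries the singular values exceeding $\frac12$. Then $\rank\cK'\leqslant4\|\cK_2\|_2^2$ and $|\tr\cK'|\leqslant2\|\cK_2\|_2^2$. Since $|\ln(1+z)-z|\leqslant|z|^2$ for $|z|\leqslant\frac12$, we have $\big|\ln|\det(\cI+\cK'')|-\RE\tr\cK''\big|\leqslant\|\cK_2\|_2^2$. Finally, $(\cI+\cK'')^{-1}(\cI+\cK)$ has at most $\rank\cK_1+\rank\cK'$ eigenvalues different from one. Their moduli are at most $C\Lambda$, and under the extra assumption they are at least $(C\Lambda)^{-1}$.
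\end{proof}

The next lemma is a form of the classical Cartan estimate.

\begin{lemma}\label{lm8}
Let $D\subset\mathbb{C}$ be a bounded domain, $X\subset D$ a compact set and $\alpha\in(0,1]$. Let $\mu$ be a measure on $X$ which gives mass at most $(2t)^\alpha$ to each disc of radius $t$. If $h\geqslant0$ is superharmonic in $D$ and $\inf_Xh\leqslant a$ with $a>0$, then
\begin{equation*}
\int e^{ch/a}\,d\mu\leqslant C,
\end{equation*}
where $c$, $C$ depend only on $D$, $X$, $\alpha$. In particular, the integrals of $h$ over $X$ and over any segment in $X$ are at most $Ca$.
\end{lemma}

\begin{proof}
Take a domain $D'$ with $X\subset D'\Subset D$. By the Riesz decomposition \cite{Ra}, $h=h_0+\int g_D(\cdot,z')\,d\nu(z')$. Here $g_D$ is the Green function, $\nu\geqslant0$ is supported in $\overline{D'}$, and $h_0\geqslant0$ is harmonic in $D'$. The Harnack inequality gives $h_0\leqslant Ca$ on $X$. Since $g_D\geqslant c$ on $X\times\overline{D'}$, the mass $|\nu|$ is at most $Ca$. Also $g_D(z,z')\leqslant\ln(C/|z-z'|)$. For small $c$, the Jensen inequality yields
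\begin{equation*}
e^{ch(z)/a}\leqslant C\int|z-z'|^{-\alpha/2}\,\frac{d\nu(z')}{|\nu|},\qquad z\in X,
\end{equation*}
unless $\nu=0$, in which case there is nothing to prove. We integrate this against $\mu$.
\end{proof}

We shall use the following consequence. Let $f$ be subharmonic inside $\Sigma$ and $f\leqslant\gamma(E)$, where $\gamma\geqslant0$ and $\gamma(E)\leqslant C\gamma(E')$ for $|E-E'|\leqslant2\e$. Then
\begin{equation}\label{Ha}
\int_{\Sigma_0}|f|\,dE\,dy\leqslant C\e\int_I\gamma\,dE+C\int_{\Sigma_+}\max(-f,0)\,dE\,dy.
\end{equation}
Indeed, cover $\Sigma_0$ by adjacent rectangles $X$ of size $\e\times4\e$, and let $D$ be the concentric rectangles of size $2\e\times6\e$. After rescaling, we apply Lemma~\ref{lm8} to $\sup_D\gamma-f$ and bound the infimum over $X$ by the mean over $X\cap\Sigma_+$.

\subsection{Reduction to a determinant}

Wherever $\tilde R$ exists, we define
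\begin{equation*}
\cK:=\tilde R(\cP_s-\tilde\cP_s)=\tilde R(\iu\delta^2\Pi_2-T\Pi_1),\qquad G(\l,s):=\det(\cI+\cK).
\end{equation*}
The operator $\cK_2(\l):=\iu\delta^2R^{out}(\l)\Pi_2$ is holomorphic in $\Sigma$, uniformly bounded and independent of $s$. We let
\begin{equation*}
w(\l,s):=\ln|G(\l,s)|-\RE\tr\cK_2(\l).
\end{equation*}
On the admissible set this function is subharmonic in each variable, by Lemmas~\ref{lm4} and~\ref{lm5}. With a large constant $C_4$ we put $\beta(E):=C_4\ell\,(N+m(E))$. By (\ref{mm}), the function $\beta$ can serve as $\gamma$ in (\ref{Ha}), and
\begin{equation}\label{be}
\int_I\beta\,dE\leqslant C\e\Theta_1.
\end{equation}

\begin{lemma}\label{lm9}
For admissible pairs, $w(\l,s)\leqslant\beta(E)$. If in addition $\l\in\Sigma_+$, then
\begin{equation*}
w(\l,s)\leqslant w(\l,-\iu)+C_5\ell N,\qquad\text{and}\qquad w(\l,s)\geqslant-\beta(E)\ \text{ when } \IM s\leqslant0.
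\end{equation*}
\end{lemma}

\begin{proof}
Since $\psi\Pi_2=0$, formula (\ref{par}) gives $\cK=\cK_1+\cK_2+\cK_3$. Here $\cK_1:=-T\tilde R\Pi_1$ has rank at most $N$ and norm $O(\e^{-1})$, and $\cK_3$ has finite rank and trace norm $O(L^{-\infty})$. The first bound follows from Lemma~\ref{lm7}, applied to $\cK_1$ and $\cK_2+\cK_3$, and from (\ref{mm}).

Let $\l\in\Sigma_+$ and $\IM s\leqslant0$. By (\ref{B}), $\IM((\cP_s-\l)u,u)\leqslant-\frac\e2\|u\|^2$, so $\|R_s\|\leqslant C/\e$. Then $(\cI+\cK)^{-1}=\cI-R_s(\cP_s-\tilde\cP_s)$ has norm $O(\e^{-1})$, and Lemma~\ref{lm7} gives the lower bound.

Finally, let $\cK^0$ be the value of $\cK$ at $s=-\iu$. Then
\begin{equation*}
G(\l,s)/G(\l,-\iu)=\det\big(\cI+(\cI+\cK^0)^{-1}(\cK-\cK^0)\big).
\end{equation*}
The term $\cK_2$ cancels in $\cK-\cK^0$. What remains is an operator of rank at most $N$ plus one of trace norm $O(L^{-\infty})$. Lemma~\ref{lm7} with $\Lambda=C\e^{-2}$ completes the proof.
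\end{proof}

\subsection{Counting formula}

We introduce the function
\begin{equation*}
\cE(s):=\e^{-2}\int_{\Sigma_-}\chi(E)\big(\beta(E)-w(\l,s)\big)\,dE\,dy.
\end{equation*}
It is non-negative and superharmonic inside $\sS$ in case (S), and in the part $\IM s>-\e/2$ of $\sS$ in case (B). It is finite for real $s$ by the next lemma.

We need two non-negative profiles supported in $[-2,2]$, with Lipschitz derivatives. The first one, $\vartheta_0\leqslant1$, equals one on $[-1,1]$. The second one, $\vartheta_1$, equals $(t+2)^2/3$ on $[-2,-1]$ and $1+2t/3$ on $[-1,1]$. We let $\phi_k(\l):=\chi(E)\vartheta_k(y/\e)$.

\begin{lemma}\label{lm10}
For real $s\in\sS$,
\begin{align}
&\Big|\sum_j\phi_0(\l_j)-\tr\chi(\Op^D_s)\Big|\leqslant C\big(\Theta_1+\cE(s)\big),\label{c0}\\
&\sum_j\phi_1(\l_j)=\tr\chi(\Op^D_s)-\frac{\cE(s)}{3\pi}+O(\Theta_1).\label{c1}
\end{align}
\end{lemma}

\begin{proof}
We have $G=G_1/G_2$, where
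\begin{equation*}
G_1:=\det\big(\cI+\hat R(\cP_s-\hat\cP_s)\big),\qquad G_2:=\det\big(\cI+\hat R(\tilde\cP_s-\hat\cP_s)\big)
\end{equation*}
are holomorphic in $\Sigma$. By the Weinstein--Aronszajn formula \cite[Ch.~IV, Sect.~6]{Ka} and Lemma~\ref{lm1}, their zeroes are the $\l_j$ and the $\tilde\l_j$ respectively, with multiplicities. Both perturbations have rank $O(L^d)$. The resolvent $\hat R$ is $O(\e^{-1})$ in $\Sigma$, and so are $R_s$ and $\tilde R$ in $\Sigma_+$. Hence
\begin{equation}\label{G1}
\ln|G_k|\leqslant C\ell L^d\ \text{ in } \Sigma,\qquad \ln|G_k|\geqslant-C\ell L^d\ \text{ in } \Sigma_+,\qquad k=1,2.
\end{equation}
By (\ref{Ha}) and the bound $|\tr\cK_2|\leqslant CL^d$, we get $\int_{\Sigma_0}|w|\,dE\,dy\leqslant C\e\ell L^d\leqslant C\Theta_1$.

The function $\RE\tr\cK_2$ is harmonic, so the Poincar\'e--Lelong formula reads
\begin{equation*}
\sum_j\phi_k(\l_j)-\sum_j\phi_k(\tilde\l_j)=\frac1{2\pi}\int\Big(\chi''(E)\vartheta_k(y/\e)+\e^{-2}\chi(E)\vartheta_k''(y/\e)\Big)w\,dE\,dy.
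\end{equation*}
The term with $\chi''$ is $O(\Theta_1)$. The other term is supported in $\Sigma_+\cup\Sigma_-$. On $\Sigma_+$ we have $|w|\leqslant\beta$, and the contribution is $O(\Theta_1)$ by (\ref{be}). On $\Sigma_-$ we write $w=\beta-(\beta-w)$ and use (\ref{be}) again, noting that $\vartheta_1''=\frac23$ there. Lemma~\ref{lm6} completes the proof.
\end{proof}

\section{Lower bounds for the determinant and behavior of its zeroes}

The main step in this section is to prove that
\begin{equation}\label{key}
\int_J\cE(s)\,ds\leqslant C\Theta_1,\qquad \mu\{s\in J:\ \cE(s)>Ct\Theta_p\}\leqslant CLe^{-t},\quad t\geqslant1.
\end{equation}
In each of the two cases we bound $w$ from below at one value of $s$ and propagate the bound by Lemma~\ref{lm8}. The theorems are then deduced in Subsection~\ref{ss:end}.

\subsection{Surface parameter}

Assume (S). It suffices to show that $\cE(\sigma_0)\leqslant C\Theta_1$, since (\ref{key}) then follows from Lemma~\ref{lm8} with $X=J\cup\{\sigma_0\}$. So we let $s=\sigma_0$. For this value the surface layer is impenetrable and the sample has quasimodes. That quasimodes produce resonances is the principle of \cite{TZ,St99}; we give a direct argument, uniform in the coefficients.

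Let $\Op':=\Op_s+T\Pi'$, where $\Pi'$ is the averaging projector for the cubes with $r_Q>-\tau/4$. The rank of $\Op'-\Op^{in}_s$ is at most $N$. By Lemma~\ref{lm6},
\begin{equation}\label{Hp}
\tr\chi(\Op')=\tr\chi(\Op_s^D)+O(L^{d-1/2}).
\end{equation}
Split the eigenvalues of $\Op'$ below $E_++2$ into groups, cutting at all gaps longer than $L^{-d-2}$. Each group has $O(L^d)$ elements and diameter $O(L^{-2})$. Let $E_1,\ldots,E_k$ be a group meeting $\supp\chi$. We claim that at least $k$ resonances lie within the distance $\frac12L^{-d-2}$ of it.

All cubes meeting $\{r>-\tau+1\}$ are forbidden for $\Op'-E_j$. By Lemma~\ref{lm2}, the corresponding orthonormal eigenfunctions are $O(L^{-\infty})$ in $H^1(\{r>-\tau/2+1\})$. We multiply them by a smooth cut-off with bounded derivatives, equal to one for $r\leqslant1$ and to zero for $r\geqslant2$. The resulting functions $e_j$ satisfy
\begin{equation*}
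\|(\Op_s-E_j)e_j\|=O(L^{-\infty}),\qquad (e_j,e_i)=\delta_{ij}+O(L^{-\infty}).
\end{equation*}
Let $M(\l)$ be the $k\times k$ matrix with the entries $(R_s(\l)e_j,e_i)$, and let $\eta:=L^{-4d-4}$. For $y>0$, Lemma~\ref{lm1} allows us to replace $R_s$ by the self-adjoint resolvent. Therefore $\IM M>0$, so $\det M\neq0$, and
\begin{equation}\label{M}
\det M(\l)\prod_{j=1}^k(E_j-\l)=1+O(L^{-\infty})\qquad\text{for } y\geqslant\eta/2.
\end{equation}
The function $G_3:=G_1\det M$ is the coefficient of $z^k$ in the polynomial
\begin{equation*}
\det\Big(\cI+\hat R\Big(\cP_s-\hat\cP_s+z\sum_j(\cdot,e_j)e_j\Big)\Big)=G_1\det(\cI+zM).
\end{equation*}
Hence $G_3$ is holomorphic in $\Sigma$, and $\ln|G_3|\leqslant C\ell L^d$ by the Cauchy estimate in $z$. Like $G_1$, it has no zeroes for $y>0$. At $\l_*:=E_1+\iu\e$ we have $\ln|G_3|\geqslant-C\ell L^d$, by (\ref{G1}) and (\ref{M}).

We apply the Jensen formula and the Borel--Carath\'eodory inequality in the disc $|\l-\l_*|\leqslant2\e$. They show that each of $G_1$, $G_3$ has $O(\ell L^d)$ zeroes $z_j$ with $|z_j-\l_*|\leqslant\frac32\e$. They also show that for $|\l-\l_*|\leqslant\frac54\e$ its logarithmic derivative equals $\sum_j(\l-z_j)^{-1}+O(\ell L^d/\e)$.

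Let $X$ be the $L^{-3d-3}$-neighbourhood of the group in $\R$, so that $|X|\leqslant CL^{-2d-3}$. Take the logarithmic derivative of (\ref{M}) at $\l\in X+\iu\eta$ and pass to imaginary parts. The zeroes of $G_3$ enter with a favourable sign and can be dropped. We obtain
\begin{equation*}
\sum_{|\l_j-\l_*|\leqslant3\e/2}\frac{\eta-\IM\l_j}{|\l-\l_j|^2}\geqslant\sum_{j=1}^k\frac{\eta}{|\l-E_j|^2}-C\ell L^{d+1}.
\end{equation*}
Now we integrate over $X$. The right hand side gives at least $\pi k-o(1)$. Each term on the left gives at most $\pi$. The resonances at distance at least $\frac12L^{-d-2}$ from the group give in total at most $C\ell L^d\cdot L^{d+2}|X|=o(1)$. This proves the claim.

Different groups produce different resonances, and $\phi_1\geqslant0$. Hence
\begin{equation*}
\sum_j\phi_1(\l_j)\geqslant\tr\chi(\Op')-CL^{d-2}\e^{-1}.
\end{equation*}
Comparing this with (\ref{c1}) and (\ref{Hp}), we get $\cE(\sigma_0)\leqslant C\Theta_1$.

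\subsection{Bulk parameter}

Assume (B). We start from an absorbing medium, $s=-\iu$, with $\l$ in the upper half-plane. We then move $s$ into the upper half-plane through the region $\RE s>\sigma_0$, move $\l$ across the real axis, and finally bring $s$ down to the real axis.

\emph{Step 1.} By Lemma~\ref{lm9}, the function
\begin{equation*}
\cE_+(s):=\e^{-2}\int_{\Sigma_+}\big(w(\l,-\iu)+C_5\ell N-w(\l,s)\big)\,dE\,dy
\end{equation*}
is non-negative and superharmonic in the part of $\sS$ where $|\IM s|>C_3\e$ or $\RE s>\sigma_0$. Moreover, $\cE_+(-\iu)\leqslant Ca_0$, where $a_0:=\ell N/\e$. We note that $a_0\leqslant C\Theta_1$ and $a_0/\e\leqslant C\Theta_2$.

Let $y_1:=2C_3\e$; we may assume that $y_1\leqslant\frac12$. The above set contains the fixed connected domain in which $|\IM s|>\frac12$ or $\RE s>\sigma_0$. Lemma~\ref{lm8} in this domain provides a point $s_1$ with $|s_1-2\iu|\leqslant1$ and $\cE_+(s_1)\leqslant Ca_0$. Consider the rectangle $|\RE s|<s_*-1$, $y_1<\IM s<y_1+5$. Its harmonic measure at $s_1$ has density at least $c$ on the part $|\RE s|\leqslant s_*-2$ of the lower side. By superharmonicity,
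\begin{equation}\label{st1}
\int_{|\sigma|\leqslant s_*-2}\cE_+(\sigma+\iu y_1)\,d\sigma\leqslant Ca_0.
\end{equation}

\emph{Step 2.} If $\IM s=y_1$, the pair $(\l,s)$ is admissible for every $\l\in\Sigma$. So $w(\cdot,s)$ is subharmonic in the whole of $\Sigma$ and is at most $\beta$. On $\Sigma_+$ we have $w(\l,-\iu)\geqslant-\beta$, so $\max(-w(\l,s),0)$ does not exceed $\beta$ plus the integrand of $\cE_+(s)$. Now (\ref{Ha}) and (\ref{be}) give
\begin{equation}\label{st2}
\cE(s)\leqslant C\big(\Theta_1+\cE_+(s)\big),\qquad \IM s=y_1.
\end{equation}

\emph{Step 3.} Cover $J$ by $O(\e^{-1})$ adjacent intervals $J_k$ of length $\e$. Let $a_k$, $k\geqslant1$, be the mean value of $\cE_+$ over $J_k+\iu y_1$. By (\ref{st1}), $\sum_{k\geqslant1}\e a_k\leqslant Ca_0$. By (\ref{st2}), the infimum of $\cE$ over $X_k:=J_k+\iu[0,y_1]$ is at most $C(\Theta_1+a_k)$. The function $\cE$ is non-negative and superharmonic in the $\e/2$-neighbourhood of $X_k$. After rescaling by $\e$ this configuration is fixed, and Lemma~\ref{lm8} yields
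\begin{equation*}
\int_{J_k}\cE\,ds\leqslant C\e(\Theta_1+a_k),\qquad \int_{J_k}\exp\Big(\frac{c\,\cE}{\Theta_1+a_k}\Big)d\mu\leqslant C\e^\alpha.
\end{equation*}
Summing the first inequalities, we get the first bound in (\ref{key}). Since $\Theta_1+a_k\leqslant C\Theta_2$ and $\e^{\alpha-1}\leqslant L$, the second inequalities and the Chebyshev inequality give the second bound.

\subsection{Asymptotics for the number of resonances}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{th1}]
The number $n_L(\e,s)$ lies between the sums $\sum_j\phi_0(\l_j)$ built with the parameters $\e/2$ and $\e$. Thus (\ref{m2}) and (\ref{m3}) follow from (\ref{c0}) and (\ref{key}) for these two parameters.

To prove (\ref{m1}), we use (\ref{c1}) with $\e^{2/3}$ in place of $\e$. The corresponding function $\phi_1$ is at least $(1-\e^{1/3})\chi(E)$ for $-\e\leqslant y\leqslant0$. The corresponding $\Theta_1$ is $O(L^d\e^{1/3}|\ln\e|)$, because $\e\geqslant L^{-1}\ln^2L$. Since $\cE\geqslant0$, we obtain (\ref{m1}).
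\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Fix $\chi$ and $J$, and apply (\ref{m3}) with $\e=\e^*_L$ and $t=3\ln L$. Then $t\Theta_p=o(L^d)$, and the measures of the exceptional sets are $O(L^{-2})$. By the Borel--Cantelli lemma, the Borel set of those $s\in J$ for which $L^{-d}D_L(\e_L^*,s)$ does not tend to zero is $\mu$-null. This holds for every $\alpha$ and every $\mu$ as in Theorem~\ref{th1}, so by the Frostman lemma this set has Hausdorff dimension zero.

Let $Z$ be the union of these sets over $J=[-k,k]$, $k\in\mathbb{N}$, and over a countable family of functions $\chi$. We choose the family so that each $\chi$ lies between two of its members which are arbitrarily close uniformly and are supported in a compact set depending only on $\chi$. Both terms in $D_L$ are monotone in $\chi$, so $D_L(\e_L^*,s)=o(L^d)$ for all $\chi$ and $s\notin Z$. If $\e_L\geqslant\e_L^*$ and $\e_L\to0$, the lower bound for $D_L(\e_L,s)$ follows from the monotonicity of $n_L$ in $\e$, and the upper bound from (\ref{m1}).

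To get (\ref{m4}), it remains to find the limit of $L^{-d}\tr\chi(\Op_s^D)$. This is the standard Dirichlet--Neumann bracketing over large fixed cells \cite{PF}. The cells meeting the boundary, the interfaces or, in case (S), the support of $U$ have total volume $o(L^d)$. Hence the limit is $\sum_k|\Om^{(k)}|\int\chi(E+s)\,d\cN^{(k)}(E)$, with $s$ omitted in case (S). We then approximate the characteristic function of $[E',E'']$ from above and from below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Let $\Lambda_L$ be the set of $j\in\mathbb{Z}^d$ such that $r(j)\geqslant-3\tau/2$ and the support of $v(\cdot-j)$ meets $\Om_L$. For a small fixed $c_2>0$ and large $L$, the function
\begin{equation*}
U:=c_2\mathbf{1}_{\Om_L}\sum_{j\in\Lambda_L}v(\cdot-j)
\end{equation*}
satisfies (S). Adding $sU$ to the potential amounts to shifting $\omega_j$, $j\in\Lambda_L$, by $c_2s$. Since the density has bounded variation, this shift changes the law of $\omega$ by at most $C|s|L^d$ in total variation.

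Fix $\chi$, and let $\e=L^{-1}\ln^5L$ and $t=(d+5)\ln L$. Let $\mathcal{B}_s$ be the event $|D_L(\e,s)|>Ct\Theta_1$, with the constant from (\ref{m3}) for $J=[0,1]$ and $\alpha=1$. This constant does not depend on $\omega$. For $0\leqslant s\leqslant L^{-d-2}$ we have $\mathbb{P}(\mathcal{B}_0)\leqslant\mathbb{P}(\mathcal{B}_s)+CL^{-2}$. We average over these $s$ and use the Fubini theorem and (\ref{m3}) with the Lebesgue measure:
\begin{equation*}
\mathbb{P}(\mathcal{B}_0)\leqslant CL^{d+3}e^{-t}+CL^{-2}\leqslant CL^{-2}.
\end{equation*}
By the Borel--Cantelli lemma, $D_L(\e,0)=o(L^d)$ almost surely. The bracketing and the ergodic theorem give $L^{-d}\tr\chi(\Op_0^D)\to|\Om|\int\chi\,d\cN$ almost surely \cite{PF}. We pass to all $\chi$, to larger $\e_L$ and to intervals exactly as in the previous proof.
\end{proof}

\end{document}
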